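\documentclass[a4paper]{article}
\usepackage[utf8]{inputenc}
\usepackage{lmodern,geometry,amssymb,amsthm,amsmath}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}
\newcommand{\N}{\mathbb{N}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbf{E}}
\renewcommand{\P}{\mathbf{P}}
\newcommand{\Var}{\mathbf{V}\mathrm{ar}}
\newcommand{\ind}[1]{\mathbf{1}_{\{#1\}}}
\newcommand{\floor}[1]{\lfloor #1\rfloor}
\newcommand{\ceil}[1]{\lceil #1\rceil}
\newcommand{\calS}{\mathcal{S}}
\newcommand{\calE}{\mathcal{E}}
\newcommand{\calA}{\mathcal{A}}
\newcommand{\calD}{\mathcal{D}}
\newcommand{\Fu}{\overline{F}}
\newcommand{\Fl}{\underline{F}}
\renewcommand{\epsilon}{\varepsilon}

\title{Branching random walk with selection: the second-order correction}
\author{Claude}
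\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
A population on the real line reproduces as a branching random walk, and only its $\phi(n)$ rightmost members are retained at generation $n$. For the critical rate $\phi(n)=\floor{\exp(an^{1/3})}$, Mallein found the first order of the extremal positions. Under a third moment assumption we obtain the next term, $\frac{\pi^2\sigma^2}{2a^3}(\log n)^2$, with an almost sure error $O(\log n)$ which is optimal for the maximum. The expansion extends to other growth rates. For a constant population size $N$, we prove that the speed is $-\frac{\pi^2\sigma^2}{2}(\log N+3\log\log N+O(1))^{-2}$, as predicted by Brunet, Derrida, Mueller and Munier. The exponent $3$ in the moment assumption cannot be lowered.
\end{abstract}

\section{Introduction}

Let $\Xi$ be a point process on $\R$, whose points are counted with multiplicity. In a branching random walk, each individual is replaced after one unit of time by its children, whose displacements from their parent form an independent copy of $\Xi$. We denote by $V(u)$ the position of an individual $u$, by $|u|$ its generation and by $u_k$ its ancestor in generation $k$. We work throughout with a supercritical process without extinction, in the boundary case:
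\begin{gather}
\P(\#\Xi\geq1)=1,\qquad \E[\#\Xi]>1,\label{H1}\\
\E\Big[\sum_{y\in\Xi}e^y\Big]=1,\qquad \E\Big[\sum_{y\in\Xi}ye^y\Big]=0,\qquad \sigma^2:=\E\Big[\sum_{y\in\Xi}y^2e^y\Big]<\infty.\label{H2}
\end{gather}
With $\zeta=\log\sum_{y\in\Xi}e^y$, our integrability condition is
\begin{equation}\label{H3}
\E\Big[\sum_{y\in\Xi}|y|^3e^y\Big]+\E\big[e^\zeta(\zeta^+)^3\big]<\infty.
\end{equation}

In the $N$-branching random walk of Brunet and Derrida \cite{BrD97}, the $N$ rightmost individuals of each generation are kept and the others are removed. Let $v_N$ be the speed of the rightmost individual. Brunet, Derrida, Mueller and Munier \cite{BDMM06} predicted that
\begin{equation}\label{conj}
v_N=-\frac{\pi^2\sigma^2}{2(\log N)^2}+(3+o(1))\,\pi^2\sigma^2\,\frac{\log\log N}{(\log N)^3}.
\end{equation}
The first term was established by B\'erard and Gou\'er\'e \cite{BeG10}, and under weaker assumptions by Mallein \cite{Mal18}. For the noisy FKPP equation, Mueller, Mytnik and Quastel \cite{MMQ11} obtained it with an error of the order of the second term. The closest result on the second term is due to Maillard \cite{Mai16}, building on Berestycki, Berestycki and Schweinsberg \cite{BBS13}. He identified this drift, and the fluctuations around it, for branching Brownian motion with selection. His theorem concerns times of order $(\log N)^3$ and a particular initial distribution, so it does not give the speed. The second term of the speed is listed as an open problem in \cite{Fly23}, and we know of no later proof.

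Mallein \cite{Mal17} let the population size vary. Given $\phi:\N\to\N$, start from one individual at $0$ and keep the $\phi(n)$ rightmost children at generation $n$ (all of them if there are fewer). Let $M_n$ and $m_n$ be the largest and smallest retained positions. For $\phi(n)=\floor{\exp(an^{1/3})}$, assuming \eqref{H3} with exponent $2$ in place of $3$, he proved that almost surely
\[
M_n\sim-\frac{3\pi^2\sigma^2}{2a^2}n^{1/3}\quad\text{and}\quad m_n\sim-\Big(\frac{3\pi^2\sigma^2}{2a^2}+a\Big)n^{1/3}.
\]
Legrand and Maillard \cite{LeM24} obtained results of this precision for time-inhomogeneous branching Brownian motions. Our main result is the following refinement.

\begin{theorem}\label{thm:main}
Let $a>0$ and $\phi(n)=\floor{\exp(an^{1/3})}$. Under \eqref{H1}--\eqref{H3}, almost surely
\begin{align*}
M_n&=-\frac{3\pi^2\sigma^2}{2a^2}n^{1/3}+\frac{\pi^2\sigma^2}{2a^3}(\log n)^2+O(\log n),\\
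m_n&=-\Big(\frac{3\pi^2\sigma^2}{2a^2}+a\Big)n^{1/3}+\frac{\pi^2\sigma^2}{2a^3}(\log n)^2+O(\log n).
\end{align*}
Moreover, no deterministic sequence $(b_n)$ satisfies $M_n=b_n+o(\log n)$ a.s.
\end{theorem}

These expansions are instances of a general formula. For $L>0$, set
\[
\mu(L)=\frac{\pi^2\sigma^2}{2(L+3\log^+L)^2}.
\]

\begin{theorem}\label{thm:general}
Assume \eqref{H1}--\eqref{H3}, and let $\phi(n)=\floor{e^{L_n}}$ with $L_n>0$. Write
\[
\Lambda_n=\sum_{1\leq k<n}\mu(L_k)\quad\text{and}\quad \calE_n=\log n+\sum_{1\leq k<n}L_k^{-3}.
\]
\begin{enumerate}
\item[(i)] Suppose that $L_n/\log n\to\infty$, that $L_n/\sqrt n\to0$, and that $|L_{n+1}-L_n|\leq L_n/n$ for large $n$. Then almost surely
\[
M_n=-\Lambda_n+O(\calE_n)\quad\text{and}\quad m_n=-\Lambda_n-L_n+O(\calE_n).
\]
\item[(ii)] If $\liminf L_n/\sqrt n>0$, then $M_n=O(\log n)$ almost surely.
\end{enumerate}
\end{theorem}

For $L_n=an^\alpha$ with $\alpha\in(0,1/2)$, this gives
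\[
M_n+\frac{\pi^2\sigma^2}{2(1-2\alpha)a^2}n^{1-2\alpha}=
\begin{cases}
\frac{3\alpha\pi^2\sigma^2}{(1-3\alpha)a^3}\,n^{1-3\alpha}\log n+O(n^{1-3\alpha})&\text{if }\alpha<1/3,\\
O(\log n)&\text{if }\alpha>1/3.
\end{cases}
\]
Part (ii) gives the logarithmic bound expected in \cite{Mal17} for $\alpha>1/2$, and covers $\alpha=1/2$ as well. For constant population size, we obtain \eqref{conj} with a sharper error term.

\begin{theorem}\label{thm:speed}
Assume \eqref{H1}--\eqref{H3} and $\E[(\max\Xi)^-]<\infty$. In the $N$-branching random walk started from $N$ individuals at $0$, the limit $v_N=\lim M_n/n$ exists a.s., and as $N\to\infty$,
\[
v_N=-\frac{\pi^2\sigma^2}{2\big(\log N+3\log\log N+O(1)\big)^2}.
\]
\end{theorem}

We do not determine whether the $O(1)$ term converges. Condition \eqref{H3} is stronger than the assumption of \cite{Mal17}, but the next result shows that the expansions are false with any smaller exponent.

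\begin{proposition}\label{prop:sharp}
Let $\beta\in(2,3)$. There is a point process satisfying \eqref{H1}, \eqref{H2}, $\E[(\max\Xi)^-]<\infty$, and \eqref{H3} with any exponent $p<\beta$ in place of $3$, for which the following holds with some $c>0$. In the setting of Theorem \ref{thm:main}, a.s. $M_n\leq-\frac{3\pi^2\sigma^2}{2a^2}n^{1/3}-cn^{1-\beta/3}$ for large $n$. In addition, $v_N\leq-\frac{\pi^2\sigma^2}{2(\log N)^2}-c(\log N)^{-\beta}$ for large $N$.
\end{proposition}

As in \cite{BDMM06,BBS13,Mai16}, we follow the population in a strip of width $w\approx\log N+3\log\log N$ during a block of about $w^3$ generations. We show that one block costs an error of order one, whatever the initial configuration, so that blocks can be concatenated. Give weight $e^{-d}$ to an individual at distance $d$ below the top of the strip. For the upper bound, at most $N$ individuals lie below the strip, so they send into it a weight $O(Ne^{-w})=O(w^{-3})$ per generation. For the lower bound, we apply both killing and selection, as in the auxiliary process B$^\flat$ of \cite{Mai16}. Instead of controlling the population size at all times, we bound the weight removed by selection with a second moment.

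Below, $c$ and $C$ are positive constants whose values vary. They depend only on the law of $\Xi$, and also on $\phi$ in statements about $n\to\infty$. We write $x\asymp y$ when $cy\leq x\leq Cy$. Assumptions \eqref{H1}--\eqref{H3} are in force, except in the proof of Proposition \ref{prop:sharp}.

Section \ref{sec:lemmas} contains the random walk estimates and a lemma on population growth. Section \ref{sec:killing} deals with the branching random walk killed outside a strip. In Section \ref{sec:selection} we prove the estimates for one block and deduce the results above.

\section{Some preliminary lemmas}\label{sec:lemmas}

\subsection{The many-to-one lemma}

If an individual $u$ has displacement $y$ and its family is given by a copy of $\Xi$ with associated value $\zeta$, we put $\xi(u)=\max(|y|,\zeta)$. Let $(X_k,\xi_k)$ be i.i.d. copies of a pair $(X,\xi)$ with law
\[
\E[F(X,\xi)]=\E\Big[\sum_{y\in\Xi}e^yF(y,\max(|y|,\zeta))\Big].
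\]
Then $X$ is centred with variance $\sigma^2>0$, $|X|\leq\xi$ and $\E[\xi^3]<\infty$. Let $S$ be the random walk with steps $X_k$. The many-to-one lemma \cite{KaP76} states that, starting from $x$, for all measurable $F\geq0$,
\begin{equation}\label{m21}
\E_x\Big[\sum_{|u|=n}e^{V(u)}F\big((V(u_k),\xi(u_k))_{1\leq k\leq n}\big)\Big]=e^x\,\E_x\big[F\big((S_k,\xi_k)_{1\leq k\leq n}\big)\big].
\end{equation}

We use three classical facts on centred walks with a finite third moment. The first is the concentration inequality \cite[Chapter III]{Pet75}:
\begin{equation}\label{conc}
\sup_{y\in\R}\P(S_m\in[y,y+h])\leq Ch/\sqrt m\qquad(h,m\geq1).
\end{equation}
The second concerns $\tau^-=\inf\{k\geq0:S_k<0\}$:
\begin{equation}\label{over}
\sup_{x\geq0}\E_x[-S_{\tau^-}]<\infty.
\end{equation}
Indeed, the ladder height $H$ has a finite second moment \cite{Don80}, and the mean overshoot is at most $\E[H^2]/\E[H]$ by \cite{Lor70}. The third is the Burkholder--Rosenthal bound \cite[Section 1.5]{Gut09}: for any bounded stopping time $\varsigma$,
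\begin{equation}\label{burk}
\E\big[|S_\varsigma-S_0|^3\big]\leq C\,\E[\varsigma^{3/2}].
\end{equation}

\subsection{Small deviation estimates up to multiplicative constants}

The proofs in \cite{Mal17} rest on logarithmic asymptotics for the probability that $S$ stays between two curves. Here we need this probability up to a constant factor.

Set $K=3+16\pi^2\sigma^2$. The constant $C_0\geq K$ is fixed in the proof of Lemma \ref{lem:super}. We consider a real number $W$ and an integer $T$ such that
\begin{equation}\label{WT}
W\geq W_0\quad\text{and}\quad C_0W^2\leq T\leq W^3,
\end{equation}
where $W_0$ is a constant that we enlarge whenever needed. A \emph{strip} is a family of intervals $I_t=(f_t,g_t)$, $0\leq t\leq T$, such that
\[
w_t:=g_t-f_t\in[W/4,4W]\quad\text{and}\quad|f_{t+1}-f_t|+|g_{t+1}-g_t|\leq KW/T.
\]
In particular, the boundaries move by at most $1/W$ per step. We set
\[
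\lambda_t=\frac{\pi^2\sigma^2}{2w_t^2},\qquad\lambda_{s,t}=\sum_{k=s}^{t-1}\lambda_k,\qquad\delta_t(x)=1+\mathrm{dist}(x,\R\setminus I_t).
\]
Under $\P_{s,x}$ the walk starts from $x$ at time $s$, and $\tau=\inf\{t\geq s:S_t\notin I_t\}$. For $0\leq s\leq t\leq T$, define the kernel
\[
Q_{s,t}\theta(x)=e^{\lambda_{s,t}}\,\E_{s,x}[\theta(S_t);\tau>t],\qquad Q_{s,t}(x,J)=Q_{s,t}\mathbf 1_J(x).
\]
All the estimates below are uniform in $W$, $T$ and the strip.

\begin{lemma}\label{lem:super}
For $s\leq t\leq T$ and $x\in I_s$,
\begin{gather}
\E_{s,x}\big[e^{\lambda_{s,t\wedge\tau}}\delta_{t\wedge\tau}(S_{t\wedge\tau})\big]\leq C\delta_s(x),\label{super}\\
Q_{s,t}(\delta_t-1)(x)\geq c(\delta_s(x)-1).\label{sub}
\end{gather}
In particular, $Q_{s,t}\delta_t\leq C\delta_s$.
\end{lemma}

\begin{proof}
Let $\eta=W/T\geq W^{-2}$. Fix a smooth compactly supported function $p:\R\to[-1,1]$ with $p(v)=\sin\pi v$ on $[0,1]$ and $p\leq0$ elsewhere. For $|\kappa|\leq1/2$, put
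\[
p_\kappa=p+\kappa p^2\quad\text{and}\quad\chi^\kappa_t(x)=w_t\,p_\kappa\big((x-f_t)/w_t\big).
\]
For $x\in I_t$ and $v=(x-f_t)/w_t$, we have $\chi^\kappa_t(x)\asymp W\sin\pi v\asymp\delta_t(x)-1$. Outside $I_t$, we have $-C_1\mathrm{dist}(x,I_t)\leq\chi_t^\kappa(x)\leq0$ for some constant $C_1\geq1$.

For a family of functions $(\chi_t)$, write $\calD\chi_t(x)=e^{\lambda_t}\E[\chi_{t+1}(x+X)]-\chi_t(x)$. Since $p$ has compact support, $\|\chi^\kappa_{t+1}-\chi^\kappa_t\|_\infty\leq C\eta$. The third derivative of $\chi_t^\kappa$ is bounded by $CW^{-2}$. Taylor's formula therefore gives, for $x\in I_t$,
\begin{equation}\label{taylor}
\calD\chi^\kappa_t(x)=\frac{\sigma^2}{2w_t}(p_\kappa''+\pi^2p_\kappa)(v)+O(\eta)=\frac{\kappa\pi^2\sigma^2}{2w_t}\big(2-3\sin^2\pi v\big)+O(\eta),
\end{equation}
with an implied constant that depends neither on $\kappa$ nor on $C_0$.

We next build a correction for the overshoot. Let $G_0(x)=\E_x[-S_{\tau^-}]$, which equals $-x$ for $x<0$, and let $G(x)=\int_0^1G_0(x+y)\,dy$. Then $G(x)\geq(-x-1)^+$, and $\E[G(x+X)]=G(x)$ for $x\geq0$. By \eqref{over}, $G$ is bounded on $\R_+$ and Lipschitz on $\R$. Let $\tilde G$ be the same function for the walk $-S$, and set
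\[
H_t(x)=C_1\big(2+G(x-f_t)+\tilde G(g_t-x)\big).
\]
On $I_t$, the function $H_t$ is bounded by a constant and harmonic for $S$. Hence $\calD H_t=O(\eta)$ on $I_t$.

Take $\kappa=C_2W\eta$, with $C_2$ so large that $\kappa\pi^2\sigma^2/w_t$ exceeds the sum of the two error terms $O(\eta)$. Then take $C_0\geq2C_2$, so that $\kappa\leq1/2$. The function $\psi_t=\chi_t^{-\kappa}+H_t$ satisfies $\psi_t\asymp\delta_t$ on $I_t$ and $\psi_t\geq1$ outside $I_t$. By \eqref{taylor}, on $I_t$ we have
\[
\calD\psi_t\leq C\eta\sin^2\pi v\leq\frac CT\psi_t\quad\text{and}\quad\calD\chi_t^\kappa\geq-C\eta\sin^2\pi v\geq-\frac CT\chi^\kappa_t.
\]
Thus $(1+C/T)^{-(t\wedge\tau)}e^{\lambda_{s,t\wedge\tau}}\psi_{t\wedge\tau}(S_{t\wedge\tau})$ is a supermartingale, which gives \eqref{super}. As $\chi^\kappa_{t+1}\leq0$ outside $I_{t+1}$, we also have $Q_{t,t+1}\chi^\kappa_{t+1}\geq(1-C/T)\chi^\kappa_t$ on $I_t$. Iterating gives \eqref{sub}.
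\end{proof}

The bound $4W$ on the width plays no special role. We take $C_0$ large enough for Lemma \ref{lem:super}, and hence part (a) of the next lemma, to hold for widths up to $5W$. The proof of part (b) uses the splitting and time reversal that are customary for ballot estimates, see e.g. \cite{AiS14}.

\begin{lemma}\label{lem:kernel}
Let $s\leq t\leq T$, $r=t-s$ and $x\in I_s$.
\begin{enumerate}
\item[(a)] $Q_{s,t}1(x)\leq C\delta_s(x)/(W\wedge\sqrt{1+r})$, and $Q_{s,t}1(x)\leq C$.
\item[(b)] For $y\in\R$, $\ Q_{s,t}(x,[y,y+1])\leq C\delta_s(x)\delta_t(y)\big/\big(W\wedge(\sqrt{1+r}+|x-y|)\big)^3$.
\item[(c)] Let $\gamma>0$ and $0\leq h\leq\gamma W/2$. If $x-f_s\geq\gamma W$, then
\[
Q_{s,t}(x,(f_t,f_t+h])\leq C_\gamma\,\delta_s(x)(1+h)^2/W^3.
\]
If $g_s-x\geq\gamma W$, the same bound holds for $[g_t-h,g_t)$.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) Let $q_r=Q_{s,s+r}1(x)$ and $b_r=W\wedge\sqrt{1+r}$. For $r\geq1$, let $m=\ceil{(r/2)\wedge W^2}$. Then $b_r\leq2\sqrt m$, $b_r\leq2b_{r-m}$ and $\lambda_{t-m,t}\leq C$. Given $\gamma>0$, the set $\{y\in I_t:\delta_t(y)<\gamma b_r\}$ is either empty or covered by two intervals of length $\gamma b_r\geq1$. We apply \eqref{conc} to the last $m$ steps on this set, and \eqref{super} on its complement. This yields
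\[
b_rq_r\leq C\delta_s(x)/\gamma+C\gamma\,b_{r-m}q_{r-m}.
\]
Choose $\gamma$ with $C\gamma\leq1/2$. Since $b_0q_0=1$, the first bound follows by induction. It implies the second one if $r>W^2$. If $r\leq W^2$, then $q_r\leq e^{\lambda_{s,t}}\leq C$.

(b) Assume first that $r\leq W^2$, so that $e^{\lambda_{s,t}}\leq C$. For $r<4$ the bound follows from Markov's inequality for $|S_t-x|^3$. For $r\geq4$, cut the $r$ steps into four consecutive pieces of length at least $r/8$, with total displacements $\Delta_1,\dots,\Delta_4$. Let $\calA=\{\tau>t,\ S_t\in[y,y+1]\}$. This event implies the event $\calA_1$ that the walk stays in the strip during the first piece. It also implies the event $\calA_4$ that
\[
S_t-S_{t-k}\in(y-g_{t-k},\,y+1-f_{t-k})
\]
for all $k$ up to the length of the last piece. The process $(S_t-S_{t-k})_k$ is a copy of $S$ started at $0$, and these intervals are the beginning of a strip of width at most $5W$. The distance from $0$ to the complement of the first interval is at most $\delta_t(y)$.

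By (a), $\P(\calA_1)\leq C\delta_s(x)/\sqrt r$. By \eqref{burk} and (a),
\[
\E[|\Delta_1|^3;\calA_1]\leq C\,\E\big[((\tau-s)\wedge r)^{3/2}\big]\leq C\sum_{k<r}\sqrt{1+k}\;\P(\tau-s>k)\leq C\delta_s(x)r.
\]
The same two bounds hold for $\calA_4$ and $\Delta_4$, with $\delta_t(y)$ in place of $\delta_s(x)$. For $i\in\{2,3\}$, we have $\E[|\Delta_i|^3]\leq Cr^{3/2}$.

Fix $i\leq4$, and integrate first over a middle piece other than the $i$th. By \eqref{conc}, the constraint on $S_t$ contributes a factor $C/\sqrt r$. The pieces being independent, we get in all four cases
\[
\E\big[(\sqrt r+|\Delta_i|)^3;\calA\big]\leq C\delta_s(x)\delta_t(y).
\]
On $\calA$ we have $\sum_i(\sqrt r+|\Delta_i|)\geq\sqrt{1+r}+|x-y|$, which proves (b) for $r\leq W^2$. For $r>W^2$, write $Q_{s,t}=Q_{s,t-m}Q_{t-m,t}$ with $m=\floor{W^2}$, and combine the previous case with \eqref{super}.

(c) Let $y\in[f_t,f_t+h]$. If $r\leq W^2$, then $|f_t-f_s|\leq r/W\leq\sqrt r$, so that $\sqrt{1+r}+|x-y|\geq\gamma W/2$. If $r>W^2$, this quantity is at least $W$. It remains to sum (b) over unit intervals. The upper boundary is treated in the same way.
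\end{proof}

For the lower bounds we impose a truncation that depends on the distance to the upper boundary, in the spirit of \cite{Aid13}. Given $B>0$, let $Q'_{s,t}$ be defined as $Q_{s,t}$, with the additional constraint
\begin{equation}\label{trunc}
\xi_{k+1}\leq B+(g_k-S_k)/2\quad\text{for } s\leq k<t.
\end{equation}

\begin{lemma}\label{lem:lower}
There are constants $\epsilon\in(0,1/100)$ and $A,B>0$ such that the following bounds hold whenever $\delta_0(x)\geq\epsilon W/2$.
\begin{enumerate}
\item[(a)] $Q_{0,s}(x,[g_s-h,g_s))\leq C(1+h)^2/W^2$ for all $s\leq T$ and $h\geq0$.
\item[(b)] $Q'_{0,t}(x,\{\delta_t\geq10\epsilon W\})\geq c$ for $W^2\leq t\leq T$.
\item[(c)] $Q'_{0,T}(x,J)\geq W^{-C}$ for $J=[g_T-A,g_T)$ and for $J=(f_T,f_T+A]$.
\end{enumerate}
\end{lemma}

\begin{proof}
If $\delta_0(x)\geq2$ and $t\geq W^2$, then \eqref{sub} and Lemma \ref{lem:kernel}(a) give
\[
c\delta_0(x)\leq Q_{0,t}(\delta_t-1)(x)\leq C\epsilon\delta_0(x)+2W\,Q_{0,t}(x,\{\delta_t\geq10\epsilon W\}),
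\]
with $c$ and $C$ independent of $\epsilon$. We fix $\epsilon$ such that $C\epsilon\leq c/2$. Then (b) holds with $Q$ in place of $Q'$. Part (a) follows from Lemma \ref{lem:kernel}(c) if $h\leq\epsilon W/6$, and from $Q_{0,s}1\leq C$ otherwise.

If \eqref{trunc} fails at time $k$, then $\xi_{k+1}>B$ and $g_k-S_k<2\xi_{k+1}$, hence $\delta_{k+1}(S_{k+1})\leq2+3\xi_{k+1}$. By \eqref{super}, $Q_{k+1,t}(\cdot,\{\delta_t\geq10\epsilon W\})\leq C\delta_{k+1}/W$. Using (a) with $h=2\xi_{k+1}$ and summing over $k$, we find
\[
(Q_{0,t}-Q'_{0,t})(x,\{\delta_t\geq10\epsilon W\})\leq\frac{CT}{W^3}\,\E\big[(1+\xi)^3;\xi>B\big].
\]
As $T\leq W^3$ and $\E[\xi^3]<\infty$, part (b) holds for $B$ large enough.

We prove (c) for the upper boundary, the other case being identical. Let $A/2\leq R\leq W/8$. Suppose that at time $s$ the walk is in $I_s$, at distance at least $\epsilon R$ from both ends and at most $R/\epsilon$ from $g_s$. During the next $\floor{\epsilon R^2}$ steps, the boundaries move by at most $\epsilon R/8$. If $A$ is large, Donsker's theorem shows that with probability at least $c$ the walk stays within $\epsilon R/8$ of the linear path from its starting point to $g_s-3R/4$. This is uniform, since the rescaled slopes are bounded. On this event the walk remains at distance at least $\epsilon R/2$ from both boundaries, and it ends at a distance in $[R/2,R]$ from the upper one. Imposing \eqref{trunc} decreases the probability by at most $R^2\P(\xi>\epsilon R/4)$, which is less than $c/2$ if $A$ is large.

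We repeat this with $R=W/8,W/16,\dots$, down to the first value $R\leq A$. There are at most $C\log W$ stages, of total duration $m\leq W^2$. By (b) at time $T-m$, we get $Q'_{0,T}(x,J)\geq c^{C\log W}$.
\end{proof}

The constants $\epsilon$, $A$ and $B$ are fixed from now on.

\subsection{Lower bounds for the growth of the population}

By \eqref{H1} and monotone convergence, there are $A_0>0$ and $\varrho>1$ such that the mean number of points of $\Xi$ in $[-A_0,\infty)$ exceeds $\varrho$. By Chernoff's bound,
\begin{equation}\label{chernoff}
\P\big(k\text{ independent copies of }\Xi\text{ have in total fewer than }\varrho k\text{ points in }[-A_0,\infty)\big)\leq e^{-ck}.
\end{equation}

\begin{lemma}\label{lem:growth}
Assume that $\phi(n)\geq n$ for large $n$ and that $\phi(n+1)/\phi(n)\to1$.
\begin{enumerate}
\item[(a)] Let $n$ be large, and suppose that generation $n$ has at least $k\geq1$ individuals in $[y,\infty)$. Outside an event of conditional probability at most $Ce^{-ck}+n^{-2}$, for every $r\geq0$ generation $n+r$ has at least $\varrho^rk\wedge\phi(n+r)$ individuals in $[y-A_0r,\infty)$.
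\item[(b)] Almost surely, generation $n$ has exactly $\phi(n)$ individuals for all large $n$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $k_r=\varrho^rk\wedge\phi(n+r)$. For large $n$ we have $k_{r+1}\leq\varrho k_r\wedge\phi(n+r+1)$. By \eqref{chernoff}, the failure probability in (a) is at most $\sum_re^{-ck_r}\leq Ce^{-ck}+n^{-2}$.

Let $Z_n$ be the population size and fix an integer $k$. For large $n$, the sequence $Z_n\wedge k$ is non-decreasing. While it is less than $k$, it increases at each step with conditional probability at least $\P(\#\Xi\geq2)>0$. Thus $Z_n\to\infty$ a.s. Since $\phi$ grows subexponentially, (b) follows from (a) by letting $n$ and then $k$ tend to infinity.
\end{proof}

\section{Branching random walk between two killing boundaries}\label{sec:killing}

\subsection{Choice of the boundaries}

A \emph{block} is a pair $(W,T)$ satisfying \eqref{WT}, together with numbers $L_0,\dots,L_T$ such that
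\[
L_0=W\quad\text{and}\quad|L_{t+1}-L_t|\leq W/(2T).
\]
Thus $L_t\in[W/2,3W/2]$. We set $N_t=\floor{e^{L_t}}$ and $\Lambda=\sum_{t<T}\mu(L_t)$. Given $g_0\in\R$ and $h\in[-W/4,W]$, define
\begin{equation}\label{strip}
w_t=L_t+3\log L_t+h,\qquad g_t=g_0-\lambda_{0,t},\qquad f_t=g_t-w_t.
\end{equation}
This is a strip, because $\lambda_t\leq8\pi^2\sigma^2W/T$ and $|w_{t+1}-w_t|\leq W/T$. Moreover,
\begin{equation}\label{compare}
|\lambda_{0,T}-\Lambda|\leq C|h|,\qquad\Lambda\leq CW,\qquad e^{w_t-L_t}\asymp e^hW^3.
\end{equation}
Consider an individual at $x$ at time $s$, and its descendants $u$ at time $t$ whose line of descent stays in the strip. Since $g_s-g_t=\lambda_{s,t}$, formula \eqref{m21} gives
\begin{equation}\label{m21Q}
\E\Big[\sum_ue^{V(u)-g_t}\theta(V(u))\Big]=e^{x-g_s}Q_{s,t}\theta(x).
\end{equation}

\subsection{Moments of the killed process}\label{subsec:killed}

Fix a block and a real number $j\in[1,\epsilon W/10]$, and let $z=e^j$. In this subsection we use the strip \eqref{strip} with
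\[
h=-2j\quad\text{and}\quad g_0=\log W-j.
\]
We start a branching random walk from finitely many points $x_i$ such that
\begin{equation}\label{init}
x_i\in[-(1-\epsilon)W,-\epsilon W]\quad\text{and}\quad1\leq\sum_ie^{x_i}\leq2.
\end{equation}
These points are in $I_0$, at distance at least $\epsilon W/2$ from both ends, and $\sum_ie^{x_i-g_0}\in[z/W,2z/W]$.

We kill every individual born outside the strip. We also kill a child $u$ of a parent located at $x$ at time $t$ if $\xi(u)>B+(g_t-x)/2$. Let $\calS_t$ be the set of individuals alive at time $t$, and
\[
Y_t(\theta)=\sum_{u\in\calS_t}e^{V(u)-g_t}\theta(V(u)).
\]
For this process, \eqref{m21Q} holds with $Q'$ in place of $Q$.

\begin{lemma}\label{lem:var}
Let $t\leq T$ and $\theta\geq0$. If $Q'_{s,t}\theta(x)\leq\beta(1+g_s-x)^3$ for all $s\leq t$ and $x\in I_s$, then $\Var(Y_t(\theta))\leq C\beta^2z$.
\end{lemma}

\begin{proof}
The process $(Y_s(Q'_{s,t}\theta))_{s\leq t}$ is a martingale with a deterministic initial value. Let $u\in\calS_s$ and $d=g_s-V(u)$. If some child of $u$ survives, then its family satisfies $\zeta\leq B+d/2$. Each surviving child lies within $B+3d/2$ of $g_{s+1}$. Hence the contribution of the children of $u$ to the martingale at time $s+1$ is at most $C\beta e^{-d/2}(1+d)^3$. Its conditional mean is at most $\beta e^{-d}(1+d)^3$. Its conditional variance is bounded by the product of these two quantities, hence by $C\beta^2e^{-d}e^{-d/4}$. Different parents reproduce independently, so by \eqref{m21Q} and Lemma \ref{lem:lower}(a),
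\[
\Var(Y_t(\theta))\leq C\beta^2\sum_{s<t}\sum_ie^{x_i-g_0}\int Q_{0,s}(x_i,dx)\,e^{-(g_s-x)/4}\leq C\beta^2\,T\,\frac zW\,\frac1{W^2}\leq C\beta^2z.\qedhere
\]
\end{proof}

Call $u\in\calS_t$ \emph{crowded} if at least $e^{L_t}$ members of $\calS_t$ lie in $[V(u),\infty)$.

\begin{lemma}\label{lem:crowded}
For all $t\leq T$,
\[
\E\Big[\sum_{u\in\calS_t\text{ crowded}}e^{V(u)-g_t}\delta_t(V(u))\Big]\leq CW^{-3}.
\]
\end{lemma}

\begin{proof}
Let $a_u=V(u)-f_t$, $\theta(x)=e^{-(x-f_t)/3}$ and
\[
U=Y_t(\theta)=e^{-w_t}\sum_{u\in\calS_t}e^{2a_u/3}.
\]
If $u$ is crowded, then $e^{2a_u/3}\leq e^{w_t-L_t}U$. Moreover, $e^{V(u)-g_t}\delta_t(V(u))\leq e^{-w_t}(1+a_u)e^{a_u}\leq Ce^{-w_t}e^{4a_u/3}$. The sum in the statement is therefore at most $Ce^{w_t-L_t}U^2\leq CW^3z^{-2}U^2$. It remains to prove that $\E[U^2]\leq Cz^2W^{-6}$.

If $x-f_s\geq\epsilon W/2$, parts (a) and (c) of Lemma \ref{lem:kernel} give
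\begin{equation}\label{far}
Q_{s,t}\theta(x)\leq C\delta_s(x)W^{-3}+Ce^{-\epsilon W/12}\leq C\delta_s(x)W^{-3}.
\end{equation}
For the other points of $I_s$, we have $g_s-x\geq W/8$ and $Q_{s,t}\theta(x)\leq C$. So Lemma \ref{lem:var} applies with $\beta=CW^{-3}$, and $\Var(U)\leq CzW^{-6}$. Applying \eqref{far} to the initial points gives $\E[U]\leq CzW^{-3}$.
\end{proof}

We now add selection. Let $\calS'_0=\calS_0$, and let $\calS'_t$ consist of the $N_t$ rightmost members of $\calS_t$ whose parent is in $\calS'_{t-1}$. Let $Y'_T(\theta)$ be the sum defining $Y_T(\theta)$, restricted to $\calS'_T$.

\begin{corollary}\label{cor:lower}
Let $0\leq\theta\leq\delta_T$ and $q\in(0,1]$ satisfy $\E[Y_T(\theta)]\geq qz$. Then
\[
\P\big(Y'_T(\theta)<qz/2\big)\leq\frac{C}{q^2z}.
\]
\end{corollary}

\begin{proof}
By \eqref{super}, $Q'_{s,T}\theta\leq C\delta_s$. Lemma \ref{lem:var} then gives $\Var(Y_T(\theta))\leq Cz$. Each member of $\calS_T\setminus\calS'_T$ has an ancestor, possibly itself, that was removed by selection at some time $t\geq1$. This ancestor is crowded, as $N_t+1\geq e^{L_t}$. By the branching property and Lemma \ref{lem:crowded},
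\[
\E[Y_T(\theta)-Y'_T(\theta)]\leq CTW^{-3}\leq C.
\]
The inequalities of Chebyshev and Markov conclude the proof.
\end{proof}

\section{Branching random walk with selection}\label{sec:selection}

\subsection{Displacement of the population during one block}

A configuration is a finite sequence $\mathbf x=(x_1\geq\dots\geq x_k)$. We write $\mathbf x\preccurlyeq\mathbf x'$ if $\mathbf x'$ has at least $k$ points and $x_i\leq x'_i$ for all $i\leq k$. Let $(\Xi_{t,i})$ be i.i.d. copies of $\Xi$. We build all processes by letting the $i$th rightmost individual at time $t$ reproduce according to $\Xi_{t,i}$. This is the coupling of \cite{BeG10,Mal17}.

\begin{lemma}\label{lem:coupling}
Consider two processes with selection, whose initial configurations satisfy $\mathbf x\preccurlyeq\mathbf x'$. Suppose that the size limits of the first are at most those of the second, and that in the first some children may be deleted before selection. Then the configurations stay ordered at all times.
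\end{lemma}

\begin{proof}
If the parents are ordered, the children in the first process inject into those in the second, without decreasing positions. Deletion and selection preserve the resulting order.
\end{proof}

We measure the position of a configuration in two ways. A functional with a similar purpose, at a coarser scale, appears in \cite{LeM24}. The first one uses the weights of the derivative martingale:
\[
\Fu(\mathbf x)=\min\Big\{b\geq x_1:\sum_i(1+b-x_i)e^{x_i-b}\leq1\Big\}.
\]
Since $e^{-d}\leq(1+d)e^{-d}\leq2e^{-d/2}$ for $d\geq0$, a configuration with exactly $k$ points satisfies
\begin{equation}\label{Fu}
\max(x_1,\,x_k+\log k)\leq\Fu(\mathbf x)\leq x_1+2\log(2k).
\end{equation}
The second one depends on a parameter $L>0$:
\[
\Fl^L(\mathbf x)=\sup\Big\{b:\sum_i\Gamma_L(x_i-b)\geq1\Big\},\quad\text{where }\Gamma_L(y)=e^{\min(y,-\epsilon L)}\ind{y\geq-(1-\epsilon)L}.
\]
It is non-decreasing for $\preccurlyeq$. It equals $-\infty$ if $\mathbf x$ has fewer than $k=\ceil{e^{\epsilon L}}$ points. Otherwise the supremum is attained, and for this value of $k$,
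\begin{equation}\label{Fl}
x_k+\epsilon L\leq\Fl^L(\mathbf x)\leq x_k+L.
\end{equation}

Fix a block. In the next two propositions, we consider the process with selection of the $N_t$ rightmost individuals at time $t$, started from any non-empty configuration with at most $N_0$ points. We write $\Fu_t$ and $\Fl_t$ for the values of $\Fu$ and $\Fl^{L_t}$ at time $t$.

\begin{proposition}\label{prop:upper}
For all $j\geq1$, $\ \P\big(\Fu_T>\Fu_0-\Lambda+Cj\big)\leq Ce^{-j/2}$.
\end{proposition}

\begin{proof}
By translation, assume that $\Fu_0=0$. Then $x_i\leq0$ and $\sum_i(1-x_i)e^{x_i}\leq1$. By \eqref{H2}, $\P(M_T>j)\leq e^{-j}$. This settles the case $j>W$, because $\Fu_T\leq M_T+CW$ and $\Lambda\leq CW$.

Let $j\leq W$, and take the strip \eqref{strip} with $g_0=h=j$. The \emph{founders} at time $0$ are the initial individuals in $I_0$. The founders at time $s\geq1$ are the children located in $(f_s,\infty)$ of the retained individuals located in $(-\infty,f_{s-1}]$. Let $\omega_s$ be the mean of $\sum e^{V(u)-g_s}\delta_s(V(u))$, summed over the founders at time $s$. Then $\omega_0\leq(1+j)e^{-j}$. For $s\geq1$, a parent at $x\leq f_{s-1}$ contributes at most $e^{x-g_s}\E[\delta_s(x+X)]\leq Ce^{-w_{s-1}}$. There are at most $N_{s-1}$ parents, so \eqref{compare} gives
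\[
\omega_s\leq Ce^{-j}W^{-3}\qquad(1\leq s\leq T).
\]
Every retained individual in $(f_t,\infty)$ at time $t$ is a founder, or descends from one along a line that stays strictly above the lower boundary.

Let $\calA$ be the event that some retained individual lies in $[g_t,\infty)$ at some time $t\leq T$. At the first such time, this individual is either a founder, or the first one to leave the strip on a line issued from a founder. It satisfies $e^{V(u)-g_t}\geq1$. By \eqref{super}, $\E_{s,x}[e^{\lambda_{s,\tau}};\tau\leq T]\leq C\delta_s(x)$, and this is trivially true for $x\notin I_s$. The many-to-one lemma now yields
\[
\P(\calA)\leq C\sum_{s\leq T}\omega_s\leq C(1+j)e^{-j}.
\]

On $\calA^c$, consider the sum $\Sigma=\sum(1+g_T-V(u))e^{V(u)-g_T}$ over the population at time $T$. The individuals in $(-\infty,f_T]$ contribute at most $N_T(1+w_T)e^{-w_T}\leq Ce^{-j}$. The others are joined to a founder by a line inside the strip. By \eqref{m21Q} and Lemma \ref{lem:kernel}(a), their mean contribution is at most
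\[
CW\sum_{s\leq T}\frac{\omega_s}{W\wedge\sqrt{1+T-s}}\leq C(1+j)e^{-j}+Ce^{-j}\,\frac{T+W^2}{W^3}.
\]
So, outside an event of probability at most $C(1+j)e^{-j}$, the event $\calA$ fails and $\Sigma\leq1$. In that case $\Fu_T\leq g_T=j-\lambda_{0,T}\leq-\Lambda+Cj$.
\end{proof}

\begin{proposition}\label{prop:lower}
Assume that $\Fl_0>-\infty$, and let $1\leq j\leq\epsilon W/10$.
\begin{enumerate}
\item[(a)] $\P\big(\Fl_T<\Fl_0-\Lambda-Cj\big)\leq Ce^{-j}$.
\item[(b)] With probability at least $1-W^Ce^{-j}$, we have $M_T\geq\Fl_0-\Lambda-Cj$, and at time $T$ at least $W^{-C}e^{L_T-j}$ individuals lie above $\Fl_0-\Lambda-L_T-C(j+\log W)$.
\end{enumerate}
\end{proposition}

\begin{proof}
Assume that $\Fl_0=0$. Delete the points below $-(1-\epsilon)W$, and lower the points above $-\epsilon W$ to that level. The new configuration satisfies $\sum_ie^{x_i}\geq1$, and after deleting further points it satisfies \eqref{init}. The properties to be proved are increasing for $\preccurlyeq$. By Lemma \ref{lem:coupling}, it is enough to prove them for the population $\calS'_T$ of Section \ref{subsec:killed}.

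(a) Let $\theta=\delta_T\ind{\delta_T\geq10\epsilon W}$. Lemma \ref{lem:lower}(b) gives $\E[Y_T(\theta)]\geq cz$. By Corollary \ref{cor:lower}, $Y'_T(\theta)\geq cz$ with probability at least $1-C/z$. We have $\theta\leq3W$ and $e^{g_T}=(W/z)e^{-\lambda_{0,T}}$. Hence, on this event,
\[
\sum_{u\in\calS'_T}e^{V(u)}\ind{\delta_T(V(u))\geq10\epsilon W}\geq e^b,\quad\text{with } b=-\lambda_{0,T}-C.
\]
For $W_0$ large, $|b-g_T|\leq\epsilon W$ and $|w_T-L_T|\leq\epsilon W$. So each individual counted in this sum satisfies $V(u)-b\in[-(1-\epsilon)L_T,-\epsilon L_T]$. It follows that $\Fl_T\geq b\geq-\Lambda-Cj$.

(b) Let $\theta=\mathbf 1_J$, where $J$ is either interval of Lemma \ref{lem:lower}(c). Then $\E[Y_T(\theta)]\geq zW^{-C}$. By Corollary \ref{cor:lower}, $Y'_T(\theta)\geq zW^{-C}$ with probability at least $1-W^C/z$. For the upper interval, this gives $M_T\geq g_T-A\geq-\Lambda-Cj$. For the lower interval, each individual contributes at most $e^{A-w_T}$ to $Y'_T(\theta)$. So at least $W^{-C}e^{L_T-j}$ individuals lie above $f_T\geq-\Lambda-L_T-C(j+\log W)$.
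\end{proof}

\subsection{Asymptotic behaviour of the extremal positions}

\begin{proof}[Proof of Theorem \ref{thm:speed}]
Let $M_{s,t}$ be the maximum at time $t$ of the process started at time $s$ from $N$ points at $0$. By Lemma \ref{lem:coupling}, $M_{0,t}\leq M_{0,s}+M_{s,t}$, and $M_{0,1}$ is integrable. As in \cite{BeG10}, Kingman's theorem shows that $M_n/n$ converges a.s. to $v_N=\lim\E[M_n]/n$.

For large $N$, consider the block $L_t=W=\log N$, $T=\floor{W^3}$, for which $\Lambda=T\mu(W)$. By Proposition \ref{prop:upper}, $\E[(\Fu_T-\Fu_0+\Lambda)^+]\leq C$ for every initial configuration. The Markov property gives $\E[M_{iT}]\leq\Fu_0+i(C-\Lambda)$, so that $v_N\leq-\mu(W)+C/T$.

For the lower bound we must control the rare losses that Proposition \ref{prop:lower} does not cover. Start from any configuration of $N$ points, and let $k=\ceil{e^{\epsilon W}}$. Let $-D_t$ be the $k$th largest point of the superposition of $\Xi_{t,1},\dots,\Xi_{t,k}$. Between times $t$ and $t+1$, the $k$th largest position in the population decreases by at most $D_t$. By \eqref{Fl},
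\[
\Delta:=(\Fl_0-\Lambda-\Fl_T)^+\leq W+A_0T+\sum_{t<T}D_t\ind{D_t>A_0}.
\]
We have $D_t\leq\sum_{i\leq k}(\max\Xi_{t,i})^-$. If $D_t>A_0$, then for each $i$ the other $k-1$ point processes have in total fewer than $k\leq\varrho(k-1)$ points in $[-A_0,\infty)$. By independence and \eqref{chernoff}, $\E[D_t;D_t>A_0]\leq Cke^{-ck}$. Proposition \ref{prop:lower}(a) then gives
\[
\E[\Delta]\leq\E[\Delta\wedge(W+A_0T)]+CTke^{-ck}\leq C+C(W+A_0T)e^{-\epsilon W/10}+CTke^{-ck}\leq C.
\]
Since $M_t\geq\Fl_t-W$, iterating yields $v_N\geq-\mu(W)-C/T$. We have shown that $v_N=-\mu(\log N)+O((\log N)^{-3})$, which is equivalent to the statement.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:general}]
We prove (i) with $L_n/\sqrt n\to0$ replaced by the weaker assumption that $L_n\leq a_0\sqrt n$ for large $n$, where $a_0=(21C_0)^{-1/2}$.

We first cut time into blocks. Take $n_0$ large, and let $n_{i+1}=n_i+\floor{(n_i\wedge L_{n_i}^3)/20}$. Let $W=L_{n_i}$. The sequence $L_k/k$ is non-increasing for $k\geq n_0$. Hence $L_{n_{i+1}}\leq1.05\,W$, and $|L_{k+1}-L_k|\leq W/n_i$ for $k\geq n_i$. For $n\in[n_{i+1},n_{i+2}]$, we obtain
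\[
C_0W^2\leq(n_i\wedge W^3)/21\leq n-n_i\leq(n_i\wedge W^3)/8.
\]
So $L_{n_i},\dots,L_n$ form a block, with $T=n-n_i$ and $\Lambda=\Lambda_n-\Lambda_{n_i}$. Each interval $[n_i,n_{i+1})$ contributes at least $c$ to the series $\sum_k(k^{-1}+L_k^{-3})$, so that $i\leq C\calE_{n_i}$.

We use the following consequence of the strong law for martingales. If $(\Delta_i)$ is a non-negative adapted sequence whose conditional second moments are bounded by a constant, then a.s. $\sum_{l<i}\Delta_l\leq Ci$ for large $i$.

For the upper bounds, Proposition \ref{prop:upper} allows us to take for $\Delta_i$ the positive parts of the increments of $\Fu_{n_i}+\Lambda_{n_i}$. Thus $\Fu_{n_i}\leq-\Lambda_{n_i}+Ci$ for large $i$. For $n\in[n_{i+1},n_{i+2})$, apply Proposition \ref{prop:upper} between times $n_i$ and $n$, with $j=4\log n$. By the Borel--Cantelli lemma, a.s. $\Fu_n\leq-\Lambda_n+C\calE_n$ for large $n$. The upper bounds on $M_n$ and $m_n$ follow from \eqref{Fu} and Lemma \ref{lem:growth}(b).

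For the lower bounds, let $\Delta_i$ be the negative part of the increment of $\Fl_{n}+\Lambda_{n}$ between $n_i$ and $n_{i+1}$, with $\Delta_i=0$ if $\Fl_{n_i}=-\infty$. As $L_n/\log n\to\infty$, Proposition \ref{prop:lower} applies for $j$ up to any fixed multiple of $\log n_i$, once $i$ is large. By its part (a) and the Borel--Cantelli lemma, a.s. $\Delta_i\leq C\log n_i$ for large $i$. The same bound shows that the variables $\Delta_i\wedge C\log n_i$ have bounded conditional second moments. By Lemma \ref{lem:growth}(b), $\Fl_{n_i}$ is finite for large $i$. Therefore, a.s.,
\[
\Fl_{n_i}\geq-\Lambda_{n_i}-Ci\quad\text{for large }i.
\]
For $n\in[n_{i+1},n_{i+2})$, apply Proposition \ref{prop:lower}(b) between times $n_i$ and $n$, with $j$ a large multiple of $\log n$. Since $W\leq n$, the failure probabilities are summable. Hence a.s., for large $n$, we have $M_n\geq-\Lambda_n-C\calE_n$, and generation $n$ has at least $k_n=n^{-C}e^{L_n}$ individuals above $y_n=-\Lambda_n-L_n-C\calE_n$.

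By Lemma \ref{lem:growth}(a) and the Borel--Cantelli lemma, a.s. for all large $n'$ and all $r\geq0$, generation $n'+r$ has at least $\varrho^rk_{n'}\wedge\phi(n'+r)$ individuals above $y_{n'}-A_0r$. Take $r=\ceil{C'\log n}$ and $n'=n-r$. Then $L_n-L_{n'}\to0$, so $\varrho^rk_{n'}\geq\phi(n)$ if $C'$ is large. Consequently
\[
m_n\geq y_{n'}-A_0r\geq-\Lambda_n-L_n-C\calE_n,
\]
which completes the proof of (i).

For (ii), choose $0<a<a_0\wedge\liminf L_n/\sqrt n$ and let $L'_n=L_n\wedge a\sqrt n$. What we have just proved applies to $(L'_n)$, for which $\Lambda_n+\calE_n=O(\log n)$. By Lemma \ref{lem:coupling}, a.s. $M_n\geq-C\log n$ for large $n$. On the other hand, $e^{M_n}$ is at most the sum $\sum_{|u|=n}e^{V(u)}$ over the process without selection. This sum is a non-negative martingale, so $\sup_nM_n<\infty$ a.s.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
For $L_k=ak^{1/3}$ we have $\calE_n=O(\log n)$ and
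\[
\mu(L_k)=\frac{\pi^2\sigma^2}{2a^2k^{2/3}}-\frac{\pi^2\sigma^2}{a^3}\,\frac{\log k}{k}+O(1/k).
\]
Summing over $k$ and applying Theorem \ref{thm:general}(i) gives both expansions.

Suppose now that $M_n=b_n+o(\log n)$ a.s., with $(b_n)$ deterministic. Then $b_n$ has the same expansion as $M_n$. Since $X$ is centred and non-degenerate, there is $\gamma>0$ such that $q=\P(\max\Xi\geq\gamma)\in(0,1)$. Given the past, the event $\{M_{t+k}\geq M_t+\gamma k\}$ has probability at least $q^k$.

Let $k=\floor{\log n/(2\log(1/q))}$ and $r=\floor{n/k}$, and set $t_i=n+ik$ for $0\leq i\leq r$. For large $n$, the increments $b_{t_{i+1}}-b_{t_i}$ are at least $-Ck$, and their sum is negative. So at least $cr$ of them are at most $\gamma k/2$. With probability at least $1-(1-n^{-1/2})^{cr}$, the maximum increases by at least $\gamma k$ over one of the corresponding intervals. In that case $\max_{n\leq t\leq2n}|M_t-b_t|\geq\gamma k/4$. This probability tends to $1$ and $k\asymp\log n$, a contradiction.
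\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:sharp}]
Let $\nu\geq1$ be integer-valued with $\P(\nu>k)\sim k^{-1}(\log k)^{-1-\beta}$, and set $\sigma^2=2\log\E[\nu]$. Let $Y$ be an independent Gaussian variable with mean $-\sigma^2$ and variance $\sigma^2$. Let $\Xi$ consist of $\nu$ points, all located at $Y$. Then \eqref{H1} and \eqref{H2} hold, $X$ is Gaussian, and $\zeta=Y+\log\nu$. The moment conditions follow from $\E[\nu(\log\nu)^p]<\infty$ for $p<\beta$.

Siblings have the same position. So, within a block, the selected configurations are unchanged if $\nu$ is replaced by $\nu\wedge N_{t+1}$ for parents at time $t$. This multiplies the intensity of $\Xi$ by $e^{-s_t}$, where
\[
s_t=\log\frac{\E[\nu]}{\E[\nu\wedge N_{t+1}]}\asymp L_t^{-\beta}.
\]
Modify \eqref{strip} by setting $g_{t+1}=g_t-\lambda_t-s_t$. As $s_t\leq W^{-2}\leq W/T$, this is still a strip, by the choice of $K$. The additional drift compensates the factor $e^{-s_t}$, so \eqref{m21Q} and its version at the exit time hold for the truncated process.

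The proof of Proposition \ref{prop:upper} uses only these first moment formulas, Lemma \ref{lem:super} and Lemma \ref{lem:kernel}(a). None of them involves $\zeta$. The proposition therefore holds here with $\Lambda+\sum_{t<T}s_t$ in place of $\Lambda$. The proofs of the upper bounds in Theorems \ref{thm:speed} and \ref{thm:general} then give
\[
v_N\leq-\mu(\log N)-c(\log N)^{-\beta}+C(\log N)^{-3}\quad\text{and}\quad M_n\leq-\Lambda_n-c\sum_{k<n}L_k^{-\beta}+C\calE_n,
\]
for large $N$ and a.s. for large $n$ respectively. Since $\beta<3$ and $L_k=ak^{1/3}$, both claims follow.
\end{proof}

\end{document}
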